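\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{esint}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\YY}{\mathsf{Y}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\Cur}{\mathbf{M}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\LIP}{\mathrm{LIP}}
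\newcommand{\LIPb}{\mathrm{LIP_b}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step #1}.}

\begin{document}
\title{Products and slices of metric currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pairs of dimensions for which the Cartesian product of two Ambrosio--Kirchheim currents is always defined. In arbitrary complete separable metric spaces we construct the product when one factor is rectifiable or has dimension at most one. In $c_0$ we exhibit a $2$-current and a normal $2$-cycle, both with finite mass and compact support, that have no product. We also find a $2$-current of finite mass in $c_0$ that cannot be sliced by a linear functional.
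\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Cartesian product and slicing are among the basic operations on currents in Euclidean spaces (\cite[4.1.8, 4.3]{Fed69}). In the theory of Ambrosio and Kirchheim \cite{AK00} (see also \cite{Lan11}), a current on a metric space is a multilinear functional of Lipschitz functions which is local, has finite mass and is jointly continuous. Push-forward and restriction are immediate in this language, whereas products and slices have been constructed only under further assumptions. Normal currents can be sliced (\cite[Theorem 5.6]{AK00}) and multiplied by an interval (\cite[Section 10]{AK00}, \cite{Wen05}), and a $1$-current can be multiplied by a measure (\cite{PS13}).

There is no doubt about what the product of a $k$-current $T$ on $\XX$ and an $m$-current $S$ on $\YY$ should be. It has to satisfy
\begin{equation}\label{eq:intro}
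(T\times S)(fg,a_1,\dots,a_k,b_1,\dots,b_m)=T(f,a_1,\dots,a_k)\,S(g,b_1,\dots,b_m)
\end{equation}
for functions $f,a_i$ on $\XX$ and $g,b_i$ on $\YY$, and to vanish in the other bidegrees. These rules determine it. The difficulty is the continuity axiom. A Lipschitz function on $\XX\times\YY$ can oscillate in both variables at once, and then one has to pass to the limit in products of weakly converging minors. That joint continuity is a real restriction is known from the examples of Williams in Carnot groups \cite{Wil12}.

\bigskip

In $\RR^d$ both operations are available for flat chains of finite mass. They would therefore be available for all compactly supported metric currents if these were flat chains, as conjectured in \cite{AK00}. The conjecture holds for $1$-currents (\cite{Sch16}, and \cite{ARB25,BCT25} for general spaces) and in top dimension (\cite{DPR16}), but Alberti, Bellettini, Marchese and Tak\'a\v{c} \cite{ABMT26} have just disproved it in all the intermediate dimensions. Bouafia and De Pauw \cite{BDP26} have identified a stronger continuity axiom that singles out flat chains. To our knowledge, it has remained open whether the original axioms suffice to form products and slices. In this note we answer both questions.

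\bigskip

Our main result is that
\begin{equation}\label{eq:main}
\text{every $k$-current and every $m$-current have a product}\quad\Longleftrightarrow\quad\min\{k,m\}\le1,
\end{equation}
where the underlying spaces range over all complete separable metric spaces.

On the positive side (Theorem \ref{thm:positive}), $T\times S$ exists for arbitrary $T$ as soon as $S$ is a superposition of rectifiable currents. By the representation theorem of Bate, Caputo, Tak\'a\v{c}, Valentine and Wald \cite{BCT25}, this covers all $1$-currents. Since $\partial T$ may have infinite mass, we cannot integrate by parts. We use multilinearity instead to reduce to test functions whose level sets are Lipschitz graphs over $\XX$, and on these graphs the continuity of $T$ applies directly.

On the negative side (Theorem \ref{thm:product}), we find compactly supported $2$-currents $T,S$ in $c_0$ with $\partial S=0$, and equi-Lipschitz maps $\pi^n$ with values in $\RR^4$, such that $\pi^n\to0$ uniformly while the product rules force
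\[
(T\times S)(1,\pi^n_1,\pi^n_2,\pi^n_3,\pi^n_4)\ge1\qquad\text{for every }n.
\]
The building blocks of $T$ and $S$ consist of $N$ layers at separated scales, each with weight $N^{-1/2}$, and their masses stay bounded because the layers add up like a stopped random walk. Every layer of $T$ has a boundary. Together with the matching layer of $S$, it contributes about $1/N$ to the product, always with the same sign. The point is that no pair of Lipschitz functions on the first factor can collect these boundaries coherently. What such a pair gains in one layer is controlled, through Wirtinger's inequality, by the tilt of a \emph{simple} $2$-vector, and these tilts telescope.

Finally, in Theorem \ref{thm:slice} we give a compactly supported $2$-current in $c_0$ whose slices by the first coordinate are not metric currents at almost every level in $(0,1)$.

\bigskip

Both examples rely on the geometry of $c_0$. For currents in Euclidean or Hilbert spaces we claim nothing beyond Theorem \ref{thm:positive}, and we do not address the same questions for the nuclear currents of \cite{BDP26}.

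\section{Preliminaries}
\subsection{Metric currents}
All metric spaces are complete and separable, and $\XX\times\YY$ carries the sum of the two distances. For Lipschitz maps, $\pi^h\wto\pi$ means pointwise convergence with bounded Lipschitz constants.

A metric $k$-current $T\in\Cur_k(\XX)$ is a multilinear functional $T(f,\pi)=T(f,\pi_1,\dots,\pi_k)$ on $\LIPb(\XX)\times\LIP(\XX)^k$ such that
\begin{enumerate}[label=\roman*)]
\item $T(f,\pi^h)\to T(f,\pi)$ whenever $\pi^h\wto\pi$,
\item $T(f,\pi)=0$ if some $\pi_i$ is constant on a neighbourhood of $\{f\ne0\}$,
\item $|T(f,\pi)|\le\prod_i\Lip(\pi_i)\int|f|\dd\mu$ for some finite Borel measure $\mu$.
\end{enumerate}
The least such $\mu$ is denoted by $\|T\|$, and $\Cur(T)\defeq\|T\|(\XX)$. The boundary is $\partial T(f,\pi)\defeq T(1,f,\pi)$, and $T$ is normal if $\partial T$ is a current.

We use the following properties from \cite[Theorem 3.5]{AK00}. A current is alternating in the $\pi_i$ and extends to $f\in L^1(\|T\|)$, so that $T(\,\cdot\,,\pi)$ is a signed measure. The extension still satisfies i) and iii), and it is strongly local: it vanishes if some $\pi_i$ is constant on $\{f\neq0\}$. In particular, a current concentrated on a closed set can be regarded as a current on that set. Moreover, the Leibniz rule holds, and it gives the chain rule
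\begin{equation}\label{eq:chain}
T(f,\psi\circ g,\pi_2,\dots,\pi_k)=\sum_{l=1}^nT(f\,\partial_l\psi\circ g,g_l,\pi_2,\dots,\pi_k)
\end{equation}
for $g\in\LIP(\XX)^n$ and smooth $\psi$ with bounded gradient (see also \cite[Theorem 2.5]{Lan11}).

On open subsets of Euclidean spaces, $\pi^h\wto\pi$ implies the weak$^*$ convergence in $L^\infty$ of all the minors of the differential. Hence each $\theta\in L^1(\RR^m)$ defines a current $\cur\theta(f,\pi)\defeq\int\theta f\det\nabla\pi$ (\cite[Example 3.2]{AK00}). We call \emph{parametrized} the currents $\varphi_\#\cur\theta$, where $\varphi:K\to\YY$ is Lipschitz, $K\subseteq\RR^m$ is compact and $\theta$ vanishes outside $K$. We say that $S\in\Cur_m(\YY)$ is \emph{decomposable} if
\begin{equation}\label{eq:dec}
S=\int S_\omega\dd\eta(\omega),\qquad\int\Cur(S_\omega)\dd\eta(\omega)<\infty,
\end{equation}
where $\eta$ is a $\sigma$-finite measure and the $S_\omega$ are parametrized. Here $\omega\mapsto S_\omega(f,\pi)$ is assumed to be measurable; by separability, so is $\omega\mapsto\|S_\omega\|(B)$ for every Borel set $B$. Every $0$-current is decomposable, being a superposition of Dirac masses. So is every rectifiable current, by \cite[Theorem 4.5]{AK00}, and every $1$-current, by \cite[Theorem 1.4]{BCT25}.

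\subsection{Products and slices}
Functions on $\XX$ or on $\YY$ are also regarded as functions on $\XX\times\YY$. The next definition is the transcription of \cite[4.1.8]{Fed69}.

\begin{defn}\label{def:product}
Let $T\in\Cur_k(\XX)$ and $S\in\Cur_m(\YY)$. A current $R\in\Cur_{k+m}(\XX\times\YY)$ is a product of $T$ and $S$ if
\[
R(fg,a,b)=\begin{cases}T(f,a)\,S(g,b)&\text{if }i=k,\\0&\text{otherwise},\end{cases}
\]
for every $f\in\LIPb(\XX)$, $g\in\LIPb(\YY)$, $a\in\LIP(\XX)^i$ and $b\in\LIP(\YY)^{k+m-i}$.
\end{defn}

\begin{lem}\label{lem:unique}
There is at most one product $R$ of $T$ and $S$, and it satisfies
\[
\|R\|\le\binom{k+m}{k}\,\|T\|\otimes\|S\|.
\]
\end{lem}
\begin{proof}
By definition, the measure $R(\,\cdot\,,a,b)$ is $T(\,\cdot\,,a)\otimes S(\,\cdot\,,b)$ if $i=k$, and zero otherwise. Let $\{(x_l,y_l)\}_l$ be dense in $\XX\times\YY$. For every $L$-Lipschitz function $p$ we have
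\begin{equation}\label{eq:min}
\min_{l\le n}\big(p(x_l,y_l)+L\,\dist(x,x_l)+L\,\dist(y,y_l)\big)\wto p(x,y)\qquad\text{as }n\to\infty.
\end{equation}
Suppose that each $\pi_i$ is a finite minimum of this kind, with constant $L_i$. There is a finite Borel partition of $\XX\times\YY$ on each piece $B$ of which $\pi_i=a_i^B(x)+b_i^B(y)$, with $a_i^B$ and $b_i^B$ both $L_i$-Lipschitz. Strong locality gives
\begin{equation}\label{eq:elementary}
R(f,\pi)=\sum_B\sum_{|I|=k}\operatorname{sgn}(I,I^c)\int_Bf\dd\big(T(\,\cdot\,,a_I^B)\otimes S(\,\cdot\,,b_{I^c}^B)\big),
\end{equation}
where $I$ ranges over increasing multi-indices. Thus $R(f,\pi)$ is determined by $T$ and $S$, and its modulus is at most $\binom{k+m}{k}\prod_iL_i\int|f|\dd(\|T\|\otimes\|S\|)$. Both facts extend to all $\pi$ by \eqref{eq:min}.
\end{proof}
When the product exists we denote it by $T\times S$. For slices we only ask for the disintegration formula, which normal currents satisfy by \cite[Theorem 5.6]{AK00}.

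\begin{defn}
A current $T\in\Cur_k(\XX)$ can be sliced by $g\in\LIP(\XX)$ if there are currents $T_s\in\Cur_{k-1}(\XX)$, defined for a.e.\ $s\in\RR$, such that for every $(f,\pi)$
\begin{equation}\label{eq:slice}
\int_\RR\psi(s)\,T_s(f,\pi)\dd s=T(f\,\psi\circ g,g,\pi)\qquad\text{for every }\psi\in C_c(\RR).
\end{equation}
\end{defn}

\subsection{Series of bivector fields}
Let $X$ be a finite product of intervals and spheres. By a \emph{bivector field} on $X$ we mean a bounded Borel field $\beta$ of alternating bilinear forms on the cotangent spaces. The weak continuity of minors shows that $(f,a,b)\mapsto\fint_Xf\,\beta(\diff a,\diff b)$ is a current, where $\fint$ denotes the average with respect to volume. By dominated convergence, the same holds on the product of $X$ with a compact probability space, the differentials being taken in the variables of $X$.

Our examples are series of such currents. As in \cite{ABMT26}, their continuity comes from convergence which is uniform on pairs of $1$-Lipschitz functions.

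\begin{lem}\label{lem:series}
Let $T_n\in\Cur_2(\XX)$, let $\mu$ be a finite measure and let $C>0$. Assume that for every $f\in\LIPb(\XX)$ and all $1$-Lipschitz $a,b$
\begin{align}
\sum_n|T_n(f,a,b)|&\le C\int|f|\dd\mu,\label{eq:seriesmass}\\
|T_n(f,a,b)|&\le C2^{-n}\big(\sup|f|+\Lip(f)\big)\qquad\text{for every }n.\label{eq:seriescont}
\end{align}
Then $\sum_nT_n\in\Cur_2(\XX)$.
\end{lem}
\begin{proof}
The sum is multilinear and local, and it has finite mass by \eqref{eq:seriesmass}. By \eqref{eq:seriescont} the series converges uniformly on equi-Lipschitz families of pairs $(a,b)$, so that the continuity axiom passes to the sum.
\end{proof}

\section{Products in general metric spaces}
\subsection{Euclidean factors}
We begin with the case in which the second factor is a top dimensional current in $\RR^m$. No assumption is made on $\partial T$.

\begin{prop}\label{prop:eucl}
Let $T\in\Cur_k(\XX)$ and $\theta\in L^1(\RR^m)$. Then $T\times\cur\theta$ exists.
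\end{prop}
\begin{proof}
We may assume $m\ge1$. Set $\mass\defeq\|T\|\otimes\LL^m$. Let $\mathcal C$ be the space of bounded continuous functions on $\XX\times\RR^m$ that vanish for $|y|$ large; it is dense in $L^1(\mass)$.
\step1 We define the candidate. Given $\pi\in\LIP(\XX\times\RR^m)^{k+m}$ and $|I|=k$, the mass bound provides a unique $\rho_I\in L^\infty(\mass)$, with $|\rho_I|\le\prod_{i\in I}\Lip(\pi_i)$, such that
\[
\int f\rho_I\dd\mass=\int_{\RR^m}T\big(f(\,\cdot\,,y),\pi_I(\,\cdot\,,y)\big)\dd y\qquad\text{for every }f\in\mathcal C.
\]
By the theorems of Rademacher and Fubini, $\nabla_y\pi$ exists $\mass$-a.e. We put
\[
D(\pi)\defeq\sum_{|I|=k}\operatorname{sgn}(I,I^c)\,\rho_I\det\nabla_y\pi_{I^c},\qquad R(f,\pi)\defeq\int f\,\theta\,D(\pi)\dd\mass.
\]
The functional $R$ is multilinear and local, has finite mass and satisfies the identities of Definition \ref{def:product}. It remains to prove that $\pi^h\wto\pi$ implies $D(\pi^h)\to D(\pi)$ weakly$^*$ in $L^\infty(\mass)$.

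Each of the two factors $\rho_I$ and $\det\nabla_y\pi_{I^c}$ is weakly$^*$ continuous, and a given component $\pi_i$ enters only one of them. Hence $D$ is continuous in each component separately.
\step2 Let $p\in\LIP(\XX\times\RR^m)^k$, and let $q=(q_1,\dots,q_m)$ have $\frac1{2m}$-Lipschitz components. By the contraction principle, for every $x\in\XX$ and $s\in\RR^m$ the equation $y+q(x,y)=s$ has a unique solution $y_s(x)$, which is $1$-Lipschitz in $x$. Set $\Gamma_s(x)\defeq(x,y_s(x))$. We claim that
\begin{equation}\label{eq:graph}
\int f\,D(p,y+q)\dd\mass=\int_{\RR^m}T(f\circ\Gamma_s,p\circ\Gamma_s)\dd s\qquad\text{for every }f\in\mathcal C,
\end{equation}
and that the right hand side is jointly continuous in $(p,q)$.

We start with the continuity. Let $(p^h,q^h)\wto(p,q)$, the $q^h$ satisfying the same bound as $q$. Since $|y^h_s(x)-y_s(x)|\le2|(q^h-q)(\Gamma_s(x))|$, we have $p^h\circ\Gamma^h_s\wto p\circ\Gamma_s$ for every $s$. For fixed $x$, the functions $s\mapsto f(\Gamma_s^h(x))$ are uniformly bounded, converge pointwise and vanish outside balls of a fixed radius centred at $q^h(x,0)$. Thus $f(\Gamma^h_s(x))\to f(\Gamma_s(x))$ in $L^1(\mass)$. By the mass bound we can replace $f\circ\Gamma_s^h$ with $f\circ\Gamma_s$, and we conclude by the continuity of $T$ and dominated convergence.

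Next we prove \eqref{eq:graph} when $p=\tilde p(g(x),y)$ and $q=\tilde q(g(x),y)$, where $g\in\LIP(\XX)^n$, the maps $\tilde p(w,y),\tilde q(w,y)$ are smooth with bounded gradients on $\RR^n\times\RR^m$, and $|\nabla_y\tilde q|\le1/2$. Let $t(x)\in\Lambda_k\RR^n$ have as components the densities of the measures $T(\,\cdot\,,g_J)$ with respect to $\|T\|$, and let $e$ be the standard $m$-vector of $\RR^m$. By \eqref{eq:chain},
\[
D(p,y+q)=\big\langle t(x)\wedge e,\ \diff\tilde p_1\wedge\dots\wedge\diff\tilde p_k\wedge\diff(y_1+\tilde q_1)\wedge\dots\wedge\diff(y_m+\tilde q_m)\big\rangle,
\]
the form being evaluated at $(g(x),y)$. The map $\Psi(w,y)\defeq(w,y+\tilde q(w,y))$ is a bilipschitz diffeomorphism, and its differential sends $t\wedge e$ to $\det(\mathrm{Id}+\nabla_y\tilde q)\,t\wedge e$, the determinant being positive. Therefore, with $\hat p\defeq\tilde p\circ\Psi^{-1}$,
\[
D(p,y+q)=\det(\mathrm{Id}+\nabla_yq)\,\big\langle t(x),(\diff_w\hat p_1\wedge\dots\wedge\diff_w\hat p_k)(g(x),y+q(x,y))\big\rangle.
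\]
As $p\circ\Gamma_s=\hat p(g,s)$, the substitution $s=y+q(x,y)$ and \eqref{eq:chain} give \eqref{eq:graph}.

In general, each function in \eqref{eq:min} is a Lipschitz function of $y$ and of finitely many distances $\dist(x,x_l)$. Mollifying in these variables, we approximate each component of $p$ and $q$ by functions of the above type without increasing its Lipschitz constant. We pass to the limit in one component at a time, using Step 1 on the left hand side of \eqref{eq:graph}. This proves the claim.
\step3 Write $\pi=(p,q)$. By homogeneity we can restrict to maps $q$ as in Step 2. For $A\subseteq\{1,\dots,m\}$, let $q^A$ be obtained from $q$ by setting to zero the components outside $A$. Since $q_l=(y_l+q_l)-y_l$, multilinearity yields
\[
D(p,q)=\sum_A(-1)^{m-|A|}D(p,y+q^A).
\]
Every term is jointly weakly$^*$ continuous by Step 2, and the proof is complete.
\end{proof}

\subsection{Decomposable factors}
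\begin{thm}[Existence of products]\label{thm:positive}
Let $T\in\Cur_k(\XX)$ and let $S\in\Cur_m(\YY)$ be decomposable. Then $T\times S$ exists. In particular, the product of two currents exists whenever one of them is rectifiable or has dimension at most one.
\end{thm}
\begin{proof}
Let first $S=\varphi_\#\cur\theta$ with $\varphi:K\to\YY$. The current $T\times\cur\theta$ is concentrated on $\XX\times K$, and its push-forward through $(x,y)\mapsto(x,\varphi(y))$ is a product of $T$ and $S$.

Now let $S$ be as in \eqref{eq:dec} and set $R_\omega\defeq T\times S_\omega$. By \eqref{eq:elementary} and \eqref{eq:min}, the map $\omega\mapsto R_\omega(f,\pi)$ is measurable. By Lemma \ref{lem:unique},
\[
|R_\omega(f,\pi)|\le\binom{k+m}k\prod_i\Lip(\pi_i)\int|f|\dd(\|T\|\otimes\|S_\omega\|).
\]
Hence $R\defeq\int R_\omega\dd\eta(\omega)$ is well defined, has finite mass, and is continuous by dominated convergence. Locality and the identities of Definition \ref{def:product} are preserved by integration. For the last assertion, note that exchanging the two factors only changes the product by the sign $(-1)^{km}$.
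\end{proof}

\begin{rem}
In particular, the current $H_\#(T\times\cur{\one_{[0,1]}})$ swept by $T$ along a Lipschitz homotopy $H$ is defined for every metric current $T$.\fr
\end{rem}

\section{Counterexamples in \texorpdfstring{$c_0$}{c0}}
In this section $C$ denotes an absolute constant, which may change from line to line. We give $\Lambda^2\RR^4$ its Euclidean structure and identify $\Lambda^4\RR^4$ with $\RR$.

\subsection{A single layer}
Let $\MM$ be the space of $4\times3$ matrices $u$, with rows $u_1,\dots,u_4\in\RR^3$, and let $\nabla_j$ be the gradient in the variable $u_j$. Set $Q\defeq[0,1]^{12}\subseteq\MM$ and fix once and for all a smooth function $\gamma$, compactly supported in the interior of $Q$, with $\int\gamma=1$. For every even permutation $(i,l,j,m)$ of $(1,2,3,4)$ we define
\[
G_{il}\defeq(\nabla_j\times\nabla_m)\gamma:\MM\to\RR^3,
\]
so that $G_{li}=-G_{il}$. Points of $\RR^4\times\MM$ are written $(\sigma,u)$ and covectors are written $(\lambda,\eta)$. We consider the following bivector fields, on $\RR^4\times\MM$ and on the unit sphere $\Sph\subseteq\RR^3$ respectively:
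\begin{equation}\label{eq:tau}
\tau_u\big((\lambda,\eta),(\lambda',\eta')\big)\defeq\sum_{i\ne l}G_{il}(u)\cdot(\lambda_i\eta'_l-\lambda_i'\eta_l),\qquad\omega_v(\zeta,\zeta')\defeq v\cdot(\zeta\times\zeta').
\end{equation}

The model test map is $\sigma+uv\in\RR^4$. The differential of $\lambda\cdot(\sigma+uv)$ is $(\lambda,\lambda\otimes v)$ in the variables $(\sigma,u)$, and $u^T\lambda$ in the variable $v$. We have
\begin{align*}
\tau_u\big((\lambda,\lambda\otimes v),(\lambda',\lambda'\otimes v)\big)&=\langle\Omega(u,v),\lambda\wedge\lambda'\rangle,&\Omega_{il}(u,v)&\defeq2\,G_{il}(u)\cdot v,\\
\omega_v(u^T\lambda,u^T\lambda')&=\langle J(u,v),\lambda\wedge\lambda'\rangle,&J_{il}(u,v)&\defeq v\cdot(u_i\times u_l),
\end{align*}
where $\Omega$ and $J$ take values in $\Lambda^2\RR^4$.

\begin{lem}\label{lem:corr}
On $Q\times\Sph$ the maps $\Omega$ and $J$ have average zero, while $\Omega\wedge J$ has average $24$.
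\end{lem}
\begin{proof}
Both maps are odd in $v$. Moreover $\Omega\wedge J=2\sum_{j<m}\big(v\cdot(\nabla_j\times\nabla_m)\gamma\big)J_{jm}$, and a direct computation gives $v\cdot(\nabla_j\times\nabla_m)J_{jm}=2|v|^2=2$. Integrating by parts twice in $u$, we see that each of the six products has average $2$.
\end{proof}

For $e\in\RR^4$ and a vector field $Z$ on $\MM$, we denote by $e\wedge Z$ the bivector field $(e\cdot\lambda)(Z\cdot\eta')-(e\cdot\lambda')(Z\cdot\eta)$. The next lemma is the algebraic core of the construction.

\begin{lem}\label{lem:calib}
For every simple unit $P\in\Lambda^2\RR^4$ there is a bivector field $\tau^P$ on $\RR^4\times\MM$, depending only on $u$ and with $|\tau^P|\le C$, such that
\begin{enumerate}[label=\roman*)]
\item $\tau-\tau^P$ is a finite sum of fields $e\wedge Z$, where $Z$ is smooth, divergence free and compactly supported in the interior of $Q$,
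\item for every $u\in Q$, $v\in\Sph$ and $\lambda,\lambda'\in\RR^4$,
\[
\big|\tau^P_u\big((\lambda,\lambda\otimes v),(\lambda',\lambda'\otimes v)\big)\big|\le C\big(|\lambda\wedge\lambda'|-\langle P,\lambda\wedge\lambda'\rangle\big).
\]
\end{enumerate}
\end{lem}
\begin{proof}
The array $G$ is the Hodge dual of the $\RR^3$-valued $2$-vector $((\nabla_j\times\nabla_m)\gamma)_{j,m}$. Hence the formulas defining $G$ and $\tau$ hold in any positively oriented orthonormal basis $(e_i)_i$ of $\RR^4$, with $\lambda_i=\lambda\cdot e_i$, $u_i=u^Te_i$ and $\eta_i=\eta^Te_i$. We choose the basis so that $P=e_1\wedge e_2$.

Let $Z_{il}$ be the vector field on $\MM$ whose $l$-th row is $G_{il}$ and whose other rows vanish, so that $\tau=\sum_{i\neq l}e_i\wedge Z_{il}$. If $(i,l,j,m)$ is an even permutation, then
\[
\operatorname{div}Z_{il}=\nabla_l\cdot(\nabla_j\times\nabla_m)\gamma.
\]
The triple product is invariant under cyclic permutations, so for fixed $i$ this function does not depend on $l$. We set $\tau^P\defeq\sum_{i\ne l}t_{il}\,e_i\wedge Z_{il}$, where
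\[
t_{13}=t_{24}=3,\qquad t_{31}=t_{42}=-3,\qquad t_{34}=t_{43}=6,
\]
and the other coefficients are zero. For every $i$ we have $\sum_{l\ne i}t_{il}=3$. Thus $\sum_{l\ne i}(1-t_{il})Z_{il}$ is divergence free, which proves i).

Let $M\defeq\lambda\wedge\lambda'$. The quantity to be estimated in ii) is
\[
\sum_{i<l}(t_{il}+t_{li})(G_{il}\cdot v)M_{il}=12\,(G_{34}\cdot v)\,M_{34}.
\]
Since $M$ is simple, $M_{12}M_{34}=M_{13}M_{24}-M_{14}M_{23}$, and therefore $(|M_{12}|+|M_{34}|)^2\le|M|^2$. This is Wirtinger's inequality, and it gives $|M_{34}|\le|M|-\langle P,M\rangle$.
\end{proof}

\subsection{Tree norms}\label{sec:tree}
We arrange many copies of the layer along a tree. The norm is modelled on the standard bounded tree in $\ell^1$, familiar from the theory of vector valued martingales (see e.g.\ \cite{Pis16}).

Let $\Al$ be a finite set and $N\ge1$. A \emph{node} is a word $\nu$ in the alphabet $\Al$ of length $|\nu|\le N$, and a \emph{leaf} is a node of length $N$. We write $\nu\preceq\mu$ if $\nu$ is a prefix of $\mu$, and $\nu|_t$ for the prefix of $\nu$ of length $t$. Let $W$ be either $\MM$ or $\RR^3$, and let $B_\alpha:\RR^4\to W$, $\alpha\in\Al$, be linear maps of norm at most $4$. Put $\theta_\alpha\lambda\defeq(\lambda,B_\alpha\lambda)$. The associated \emph{tree space} is
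\[
\prod_{|\nu|<N}(\RR^4\times W)\times\prod_{|\nu|=N}\RR^4.
\]
A covector $\xi$ on it has components $\xi_\nu=(\lambda_\nu,\eta_\nu)$ for $|\nu|<N$, and $\xi_\nu=\lambda_\nu$ at the leaves. We set
\[
\delta_\nu\xi\defeq\xi_\nu-\sum_{\alpha\in\Al}\theta_\alpha\lambda_{\nu\alpha}\quad\text{if }|\nu|<N,\qquad\delta_\nu\xi\defeq\lambda_\nu\quad\text{if }|\nu|=N,\qquad\|\xi\|\defeq\sum_\nu|\delta_\nu\xi|_1,
\]
where $|\,\cdot\,|_1$ is the $\ell^1$ norm of the coordinates. The map $\xi\mapsto(\delta_\nu\xi)_\nu$ is triangular and invertible. We give the tree space the norm dual to $\|\,\cdot\,\|$, with which it is isometric to a finite dimensional $\ell^\infty$ space.

For two covectors $\xi,\xi'$ we define the alternating bilinear expressions
\[
M_\nu\defeq\lambda_\nu\wedge\lambda_\nu',\qquad\Delta_\nu\defeq\xi_\nu\wedge\xi_\nu'-\sum_{\alpha\in\Al}\theta_\alpha\lambda_{\nu\alpha}\wedge\theta_\alpha\lambda'_{\nu\alpha},
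\]
the second one for $|\nu|<N$. Taking the $\Lambda^2\RR^4$ component of $\Delta_\nu$ we get
\begin{equation}\label{eq:Msplit}
\Big|M_\nu-\sum_{\alpha\in\Al}M_{\nu\alpha}\Big|\le|\Delta_\nu|.
\end{equation}

\begin{lem}\label{lem:tree}
For all covectors $\xi,\xi'$ the following hold.
\begin{enumerate}[label=\roman*)]
\item $\sum_{|\nu|<N}|\Delta_\nu|+\sum_{|\nu|=N}|M_\nu|\le25\,\|\xi\|\|\xi'\|$.
\item Let $\beta_\nu$, $|\nu|<N$, be alternating bilinear forms on $\RR^4\times W$, and define $b_{\nu,\alpha}\in\Lambda^2\RR^4$ by $\langle b_{\nu,\alpha},\lambda\wedge\lambda'\rangle=\beta_\nu(\theta_\alpha\lambda,\theta_\alpha\lambda')$. If $|\beta_\nu|\le\Lambda$ for every $\nu$ and $|\sum_{\nu\alpha\preceq\mu}b_{\nu,\alpha}|\le\Lambda$ for every node $\mu$, then
\[
\Big|\sum_{|\nu|<N}\beta_\nu(\xi_\nu,\xi'_\nu)\Big|\le C\Lambda\,\|\xi\|\|\xi'\|.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Set $m_\nu\defeq\sum_{\mu\succeq\nu}|\delta_\mu\xi|_1$ and define $m'_\nu$ likewise. The vector $\lambda_\nu$ is the sum of the $\RR^4$ components of $\delta_\mu\xi$ over $\mu\succeq\nu$, so $|\lambda_\nu|\le m_\nu$. In the decomposition $\xi_\nu=\delta_\nu\xi+\sum_\alpha\theta_\alpha\lambda_{\nu\alpha}$ the terms have Euclidean norm at most $m_\nu-\sum_\alpha m_{\nu\alpha}$ and $5m_{\nu\alpha}$ respectively. Expanding $\xi_\nu\wedge\xi_\nu'$ we obtain
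\[
|\Delta_\nu|\le25\Big(m_\nu m_\nu'-\sum_\alpha m_{\nu\alpha}m'_{\nu\alpha}\Big).
\]
At the leaves $|M_\nu|\le m_\nu m'_\nu$. The sum telescopes, and i) follows.

By bilinearity it suffices to prove ii) when the only nonzero terms in the two norms are $\delta_\mu\xi$ and $\delta_{\mu'}\xi'$. Let $\lambda,\lambda'$ be their $\RR^4$ components. Then $\xi_\mu=\delta_\mu\xi$, we have $\xi_\nu=\theta_\alpha\lambda$ whenever $\nu\alpha\preceq\mu$, and all the other components of $\xi$ vanish; similarly for $\xi'$. If $\bar\mu$ is the longest common prefix of $\mu$ and $\mu'$, the sum in ii) equals
\[
\Big\langle\sum_{\nu\alpha\preceq\bar\mu}b_{\nu,\alpha},\lambda\wedge\lambda'\Big\rangle+\beta_{\bar\mu}(\xi_{\bar\mu},\xi'_{\bar\mu}),
\]
the last term being absent if $\bar\mu$ is a leaf. The estimate follows.
\end{proof}

\subsection{The finite dimensional construction}
Given bivector fields $\bt$ on $X$ and $\bs$ on $Y$ and a smooth map $\pi:X\times Y\to\RR^4$, we denote by $\bt[\pi]$ and $\bs[\pi]$ the $\Lambda^2\RR^4$-valued functions with components $\bt(\diff_x\pi_i,\diff_x\pi_l)$ and $\bs(\diff_y\pi_i,\diff_y\pi_l)$.

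\begin{prop}\label{prop:block}
Let $N\ge1$ and $\rho>0$. There are finite dimensional $\ell^\infty$ spaces $E$ and $F$, a parallelepiped $X\subseteq E$ and a product of spheres $Y\subseteq F$, both within distance $\rho$ of the origin, bivector fields $\bt$ on $X$ and $\bs$ on $Y$, and a smooth map $\pi:E\times F\to\RR^4$ such that
\begin{enumerate}[label=\roman*)]
\item $|\bt(\xi,\xi')|\le C\|\xi\|\|\xi'\|$ for $\xi,\xi'\in E^*$, and $|\bs(\xi,\xi')|\le C\|\xi\|\|\xi'\|$ for $\xi,\xi'\in F^*$,
\item $\fint_Y\bs(\diff a,\diff b)=0$ for all Lipschitz functions $a,b$ on $Y$,
\item on $X\times Y$ we have $|\pi|\le\rho$ and $\Lip(\pi)\le C$, and $\fint_{X\times Y}\bt[\pi]\wedge\bs[\pi]\ge1$,
\item $|\fint_X\bt(\diff a,\diff b)|\le CN^{-1/2}$ for all $1$-Lipschitz functions $a,b$ on $X$.
\end{enumerate}
\end{prop}
\begin{proof}
The construction depends on a number $\varepsilon\in(0,1)$ and on radii $r_0,\dots,r_{N-1}$ with
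\begin{equation}\label{eq:radii}
0<r_j\le\varepsilon r_{j-1},\qquad r_{-1}\defeq1.
\end{equation}
We fix $\varepsilon$ in Step 3, in such a way that i), ii) and iii) hold for all such radii. The radii are chosen in Steps 5 and 6.

\step1 We define the alphabet and a stopping rule. Partition $Q$ and $\Sph$ into finitely many Borel cells with diameter at most $1/N$ and negligible boundary. Let $\Al$ be the set of the products $\alpha=Q_\alpha\times D_\alpha$ of a cell of $Q$ and a cell of $\Sph$, and choose $(u_\alpha,v_\alpha)\in\alpha$. We call a word $\alpha_0\cdots\alpha_{j-1}$ \emph{alive} if $j<N$ and
\[
\Big|\sum_{t<l}\Omega(u_{\alpha_t},v_{\alpha_t})\Big|\le K\sqrt N,\qquad\Big|\sum_{t<l}J(u_{\alpha_t},v_{\alpha_t})\Big|\le K\sqrt N\qquad\text{for every }l\le j,
\]
where $K$ is an absolute constant that we now choose.

Let $(U_j,V_j)$, $0\le j<N$, be independent and uniformly distributed on $Q\times\Sph$, and let $\alpha_j\in\Al$ contain $(U_j,V_j)$. Let $\kappa\le N$ be the first $j$ for which $\alpha_0\cdots\alpha_{j-1}$ is not alive. The partial sums of $\Omega(U_j,V_j)$ and of $J(U_j,V_j)$ are martingales with bounded increments. Since $\Omega$ and $J$ are Lipschitz and the cells have diameter at most $1/N$, they differ by at most $C$ from the sums above. By Doob's inequality we can fix $K$ so that $\kappa=N$ with probability at least $1/2$. The random variables
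\[
\bar\Omega\defeq N^{-1/2}\sum_{j<\kappa}\Omega(U_j,V_j),\qquad\bar J\defeq N^{-1/2}\sum_{j<\kappa}J(U_j,V_j)
\]
are bounded by $C$. The event $\{j<\kappa\}$ depends only on the pairs of index less than $j$. Hence the terms with two different indices have zero expectation, and Lemma \ref{lem:corr} gives
\begin{equation}\label{eq:twelve}
\EE[\bar\Omega\wedge\bar J]=24\,\frac{\EE[\kappa]}N\ge12.
\end{equation}

\step2 We define the spaces and the fields. Let $E$ be the tree space with $W=\MM$ and $B_\alpha\lambda=\lambda\otimes v_\alpha$, and let $F$ be the one with $W=\RR^3$ and $B_\alpha\lambda=u_\alpha^T\lambda$. Their norms do not depend on $\varepsilon$ or on the radii. We denote the coordinates of $E$ by $\sigma^\nu\in\RR^4$ and $u^\nu\in\MM$, and the $\RR^3$ coordinates of $F$ by $v^\nu$. Set
\[
X\defeq\big\{\sigma^\nu\in[0,\varepsilon r_{|\nu|-1}]^4\text{ for }|\nu|\le N,\quad u^\nu\in r_{|\nu|}Q\text{ for }|\nu|<N\big\}.
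\]
Let $Y$ be the set of the points of $F$ whose $\RR^4$ coordinates vanish and for which $v^\nu\in r_{|\nu|}\Sph$ for every $|\nu|<N$. We write $\hat u^\nu\defeq u^\nu/r_{|\nu|}$ and $\hat v^\nu\defeq v^\nu/r_{|\nu|}$.

If $\nu=\alpha_0\cdots\alpha_{j-1}$ is alive we put
\[
g_\nu(x)\defeq\prod_{t<j}\one_{Q_{\alpha_t}}(\hat u^{\nu|_t}),\qquad g'_\nu(y)\defeq\prod_{t<j}\one_{D_{\alpha_t}}(\hat v^{\nu|_t}),
\]
and otherwise $g_\nu=g_\nu'\defeq0$. We define
\[
\bt(\xi,\xi')\defeq N^{-1/2}\sum_{|\nu|<N}g_\nu\,\tau_{\hat u^\nu}(\xi_\nu,\xi'_\nu),\qquad\bs(\xi,\xi')\defeq N^{-1/2}\sum_{|\nu|<N}g'_\nu\,\omega_{\hat v^\nu}(\eta_\nu,\eta'_\nu).
\]
The field $\bs$ depends only on the restrictions of $\xi,\xi'$ to the tangent space of $Y$. As $g'_\nu$ does not depend on $v^\nu$, Stokes' theorem on each sphere gives ii).

To prove i), fix $x\in X$ and a node $\mu=\alpha_0\cdots\alpha_{j-1}$ with $j\ge1$. The indices $t<j$ with $g_{\mu|_t}(x)=1$ form an interval $\{0,\dots,l\}$. The word $\mu|_l$ is alive, and $\hat u^{\mu|_t}\in Q_{\alpha_t}$ for $t<l$. Therefore
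\[
\Big|\sum_{t<j}g_{\mu|_t}(x)\,\Omega(\hat u^{\mu|_t},v_{\alpha_t})\Big|\le K\sqrt N+C,
\]
and Lemma \ref{lem:tree} ii) bounds $\bt$. The same argument, with $J(u_{\alpha_t},\hat v^{\mu|_t})$, bounds $\bs$.

\step3 We define $\pi$. Let $p>0$ be a small absolute constant, to be fixed in Step 4. Extend the two partitions to $\MM$ and $\RR^3$ through the nearest point projections onto $Q$ and $\Sph$, and mollify the characteristic functions of the cells. Taking products we get a smooth partition of unity $(\chi_\alpha)_{\alpha\in\Al}$ on $\MM\times\RR^3$. If the mollification radius is small enough, then:
\begin{itemize}
\item $\chi_\alpha(u,v)\neq0$ implies $|u-u_\alpha|\le2/N$ if $u\in Q$, and $|v-v_\alpha|\le2/N$ if $v\in\Sph$;
\item for every $(u,v)\in Q\times\Sph$ outside a set of normalized measure at most $p/N$, the function $\chi_\alpha$ of the cell $\alpha$ containing $(u,v)$ equals $1$ near $(u,v)$.
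\end{itemize}
For $\nu=\alpha_0\cdots\alpha_{j-1}$ set $\chi^\nu\defeq\prod_{t<j}\chi_{\alpha_t}(\hat u^{\nu|_t},\hat v^{\nu|_t})$. Then $\sum_\alpha\chi^{\nu\alpha}=\chi^\nu$ and $\sum_{|\nu|=j}\chi^\nu=1$. We define
\[
\pi\defeq\sum_{|\nu|<N}\chi^\nu\Big(\sigma^\nu+\frac{u^\nu v^\nu}{r_{|\nu|}}\Big)+\sum_{|\nu|=N}\chi^\nu\sigma^\nu.
\]

Let $\hat Y$ be the convex hull of $Y$. By \eqref{eq:radii}, on $X\times\hat Y$ the factor multiplying $\chi^\nu$ is bounded by $C\varepsilon r_{|\nu|-1}$, while $\|\diff\chi^\nu\|\le C'/r_{|\nu|-1}$. Here $C'$ depends on $N$ and on the partition of unity, but not on $\varepsilon$ or on the radii. We can thus fix $\varepsilon$ so small that $X$ and $Y$ lie within distance $\rho$ of the origin, that $|\pi|\le\rho$, and that the terms of $\diff\pi_i$ in which some $\chi^\nu$ is differentiated have total norm at most $1$.

The remaining part of $\diff_x\pi_i$ is the covector $\xi$ with $\xi_\nu=\chi^\nu(e_i,e_i\otimes\hat v^\nu)$ for $|\nu|<N$ and $\xi_\nu=\chi^\nu e_i$ at the leaves, where $(e_i)_i$ is now the standard basis. If $y\in Y$ and $|\nu|<N$, then
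\[
|\delta_\nu\xi|_1=\Big|\sum_\alpha\chi^{\nu\alpha}\,e_i\otimes(\hat v^\nu-v_\alpha)\Big|_1\le\frac CN\chi^\nu,
\]
so that $\|\xi\|\le C$. The remaining part of $\diff_y\pi_i$ agrees, on the linear span of $Y$, with the covector that has components $\chi^\nu(e_i,(\hat u^\nu)^Te_i)$ for $|\nu|<N$ and $\chi^\nu e_i$ at the leaves. By the same computation this covector has norm at most $C$ at every point of $X\times\hat Y$. Since $X$ and $\hat Y$ are convex, $\Lip(\pi)\le C$ on $X\times Y$. By i), also $|\bt[\pi]|+|\bs[\pi]|\le C$. These constants do not depend on $p$.

\step4 We complete the proof of iii). Given $(x,y)\in X\times Y$, let $\nu_0$ be the empty word and define recursively
\[
(U_j,V_j)\defeq(\hat u^{\nu_j},\hat v^{\nu_j}),\qquad\nu_{j+1}\defeq\nu_j\alpha_j,\quad\text{where }\alpha_j\ni(U_j,V_j).
\]
The node $\nu_j$ depends only on variables of level less than $j$. Hence, under the normalized volume of $X\times Y$, the pairs $(U_j,V_j)$ are independent and uniformly distributed, as in Step 1. Moreover $g_{\nu_j}(x)=g'_{\nu_j}(y)=\one_{\{j<\kappa\}}$.

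Outside a set of measure at most $p$, near $(x,y)$ we have $\chi^\nu=1$ for $\nu\in\{\nu_0,\dots,\nu_N\}$ and $\chi^\nu=0$ for all the other nodes. At such points $\bt[\pi]=\bar\Omega$ and $\bs[\pi]=\bar J$. All four quantities are bounded by $C$ everywhere, so \eqref{eq:twelve} gives
\[
\fint_{X\times Y}\bt[\pi]\wedge\bs[\pi]\ge12-Cp\ge1
\]
if $p$ is small enough.

\step5 We reduce iv) to a claim on one level of the tree. Let $|\nu|<N$ and let $P$ be a simple unit $2$-vector. By Lemma \ref{lem:calib} ii), the definition of $\Delta_\nu$ and \eqref{eq:Msplit}, there are absolute constants $c_1,c_2>0$ such that
\begin{align*}
|\tau_u^P(\xi_\nu,\xi'_\nu)|&\le C|\Delta_\nu|+c_1\sum_\alpha\big(|M_{\nu\alpha}|-\langle P,M_{\nu\alpha}\rangle\big)\\
&\le c_2|\Delta_\nu|+c_1\sum_\alpha|M_{\nu\alpha}|-c_1\langle P,M_\nu\rangle.
\end{align*}
As $g_\nu\in\{0,1\}$, it follows that
\begin{equation}\label{eq:pointwise}
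g_\nu\tau_{\hat u^\nu}(\xi_\nu,\xi_\nu')-c_2|\Delta_\nu|-c_1\sum_\alpha|M_{\nu\alpha}|\le g_\nu(\tau-\tau^P)_{\hat u^\nu}(\xi_\nu,\xi_\nu')-c_1\langle P,M_\nu\rangle.
\end{equation}

Let $X_j$ be the projection of $X$ on the variables $\sigma^\nu$ with $|\nu|\le j$ and $u^\nu$ with $|\nu|<j$. It depends only on $r_0,\dots,r_{j-1}$, and $X_N=X$. For Lipschitz functions $a,b$ on $X_j$ we take $\xi=\diff a$, $\xi'=\diff b$ and set
\[
\mathcal F_j(a,b)\defeq\fint_{X_j}\bigg(\sum_{|\nu|<j}\Big(g_\nu\tau_{\hat u^\nu}(\xi_\nu,\xi'_\nu)-c_2|\Delta_\nu|\Big)-c_1\sum_{|\nu|=j}|M_\nu|\bigg).
\]
Let $\Phi_j$ be the supremum of $\mathcal F_j$ over the pairs that are $1$-Lipschitz for the \emph{Euclidean} distance. Clearly $\Phi_0=0$. We claim that, for fixed $r_0,\dots,r_{j-1}$,
\begin{equation}\label{eq:claim}
\limsup_{r_j\searrow0}\Phi_{j+1}\le\Phi_j.
\end{equation}

Assume the claim. There is $L$, independent of the radii, such that functions which are $1$-Lipschitz for the norm of $E$ are $L$-Lipschitz for the Euclidean distance. By \eqref{eq:claim} we can choose $r_0,\dots,r_{N-1}$ one after the other so that \eqref{eq:radii} holds and $\Phi_N\le L^{-2}$. If $a,b$ are $1$-Lipschitz for the norm of $E$, then $\mathcal F_N(a,b)\le1$ by homogeneity, and $\|\diff a\|,\|\diff b\|\le1$ a.e. Lemma \ref{lem:tree} i) now gives
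\[
\sqrt N\fint_X\bt(\diff a,\diff b)\le1+\fint_X\Big(c_2\sum_{|\nu|<N}|\Delta_\nu|+c_1\sum_{|\nu|=N}|M_\nu|\Big)\le C.
\]
Exchanging $a$ and $b$ we obtain iv).

\step6 We prove \eqref{eq:claim}. Take a sequence of values $r^h\searrow0$ of $r_j$. The corresponding sets $X_{j+1}$ have the form $X_j\times R_h$, where the $R_h$ are boxes that contain $0$ and whose diameters tend to $0$. Let $a_h,b_h$ be $1$-Lipschitz on $X_j\times R_h$ and vanish at the origin. We have to show that $\limsup_h\mathcal F_{j+1}(a_h,b_h)\le\Phi_j$. Passing to a subsequence, we can assume that this $\limsup$ is a limit and that $(a_h,b_h)(\,\cdot\,,0)$ converges uniformly to a pair $(a,b)$ of $1$-Lipschitz functions on $X_j$.

For every choice of $z_h\in R_h$ we have $(a_h,b_h)(\,\cdot\,,z_h)\wto(a,b)$. By the weak continuity of minors, for every bivector field $\beta$ on $X_j$,
\begin{equation}\label{eq:weak}
\fint_{X_j\times R_h}\beta(\diff a_h,\diff b_h)\to\fint_{X_j}\beta(\diff a,\diff b).
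\end{equation}
If $|\nu|<j$, both $g_\nu\tau_{\hat u^\nu}$ and $\Delta_\nu$ involve only the variables of $X_j$. By \eqref{eq:weak} the average of the first converges, and by duality the average of $|\Delta_\nu|$ is lower semicontinuous.

Now let $|\nu|=j$ and fix $\delta>0$. Since $M_\nu(\diff a,\diff b)$ is simple a.e., there is a Borel map $P_\nu$ on $X_j$, taking finitely many simple unit values, such that
\[
\langle P_\nu,M_\nu(\diff a,\diff b)\rangle\ge|M_\nu(\diff a,\diff b)|-\delta\qquad\text{a.e.}
\]
We apply \eqref{eq:pointwise} to $(\diff a_h,\diff b_h)$ with $P=P_\nu$. By \eqref{eq:weak}, the average of the last term on its right hand side has a limit not larger than $c_1\delta-c_1\fint_{X_j}|M_\nu(\diff a,\diff b)|$.

We show that the average of the first term on that side tends to zero. By Lemma \ref{lem:calib} i), it is a finite sum of expressions
\[
I_h(g)\defeq\fint_{X_j\times R_h}g\,\big(\partial_ea_h\,\partial_Zb_h-\partial_eb_h\,\partial_Za_h\big).
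\]
Here $g\in L^\infty(X_j)$ does not depend on $h$, $\partial_e$ is a derivative in the variable $\sigma^\nu$, and $\partial_Z=Z(u^\nu/r^h)\cdot\nabla_{u^\nu}$, with $Z$ divergence free and compactly supported in the interior of $Q$. The functionals $I_h$ are equibounded on $L^1(X_j)$, so we may assume that $g$ is smooth and compactly supported in the interior of $X_j$. Recall that $g$ does not depend on $u^\nu$. We integrate by parts in $\sigma^\nu$ and $u^\nu$, first for smooth $b_h$ and then by approximation. The second derivatives cancel and we get
\[
I_h(g)=-\fint\partial_eg\;a_h\,\partial_Zb_h=-\fint\partial_eg\,\big(a_h-a_h|_{u^\nu=0}\big)\,\partial_Zb_h,
\]
where the second equality holds because $\int\partial_Zb_h\dd u^\nu=0$. Hence $I_h(g)=O(r^h)$.

Adding all the contributions and letting $\delta\searrow0$, we conclude that $\limsup_h\mathcal F_{j+1}(a_h,b_h)\le\mathcal F_j(a,b)\le\Phi_j$.
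\end{proof}

\subsection{Failure of products}
We can now prove the negative half of \eqref{eq:main}.

\begin{thm}[Currents without a product]\label{thm:product}
There are compactly supported $T,S\in\Cur_2(c_0)$, with $\partial S=0$, that have no product. Moreover, for all $k,m\ge2$ there are compactly supported currents in $\Cur_k(c_0)$ and $\Cur_m(c_0)$ that have no product.
\end{thm}
\begin{proof}
For $n\ge1$, let $E_n,F_n,X^n,Y^n,\bt_n,\bs_n,\pi^n$ be given by Proposition \ref{prop:block} with $N=4^n$ and $\rho=2^{-n}$. The $c_0$-sums of the spaces $E_n$ and of the spaces $F_n$ are both isometric to $c_0$. They contain the compact sets $\XX\defeq\prod_nX^n$ and $\YY\defeq\prod_nY^n$, which we endow with the products $\mu$ and $\mu'$ of the normalized volumes.
\step1 Denoting by $\diff_n$ the differential in the $n$-th factor, we define the currents
\[
T_n(f,a,b)\defeq\int_\XX f\,\bt_n(\diff_na,\diff_nb)\dd\mu,\qquad S_n(f,a,b)\defeq\int_\YY f\,\bs_n(\diff_na,\diff_nb)\dd\mu'.
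\]
A $1$-Lipschitz function $a$ on $\XX$ or on $\YY$ is a.e.\ differentiable with respect to any finite set of factors. The dual of an $\ell^\infty$-sum is an $\ell^1$-sum, so $\sum_n\|\diff_na\|\le1$ a.e. On $\YY$ we extend tangential differentials to $F_n$ with the same norm. Thus \eqref{eq:seriesmass} follows from item i) of Proposition \ref{prop:block}.

To check \eqref{eq:seriescont}, freeze the $n$-th variable of $f$ at a fixed point. By i), this changes $T_n(f,a,b)$ or $S_n(f,a,b)$ by at most $C2^{-n}\Lip(f)$. Then integrate in the $n$-th variable first, and use iv) or ii). By Lemma \ref{lem:series}, $T\defeq\sum_nT_n$ and $S\defeq\sum_nS_n$ are currents, and $\partial S=0$ by ii).
\step2 Suppose that $R$ is a product of $T$ and $S$. By Lemma \ref{lem:unique} it is concentrated on $\XX\times\YY$, and we regard it as a current on this space. The map $\pi^n$ is a smooth function of the finitely many coordinates of $E_n$ and $F_n$. We expand $R(1,\pi^n)$ by \eqref{eq:chain} and apply Definition \ref{def:product}. Only the terms with two coordinates from each factor survive, and only $T_n$ and $S_n$ contribute to them. Hence, by iii),
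\[
R(1,\pi^n)=\fint_{X^n\times Y^n}\bt_n[\pi^n]\wedge\bs_n[\pi^n]\ge1\qquad\text{for every }n.
\]
Again by iii), $\pi^n\wto0$ on $\XX\times\YY$. This contradicts the continuity of $R$.
\step3 Let $k,m\ge2$. Using Proposition \ref{prop:eucl}, we multiply $T$ and $S$ by unit cubes of dimensions $k-2$ and $m-2$, with coordinates $z$ and $z'$. The resulting currents live in spaces bilipschitz equivalent to $c_0$. If $R'$ were a product of them, then $R(f,\pi)\defeq R'(f,\pi,z,z')$, with $f$ and $\pi$ independent of $z,z'$, would be a product of $T$ and $S$.
\end{proof}

\begin{rem}
Each $S_n$ is a superposition of spheres, and $S$ is a normal cycle. Nevertheless, Theorem \ref{thm:positive} shows that $S$ is not decomposable, even though \eqref{eq:dec} allows any finite loss of mass.\fr
\end{rem}

\subsection{Failure of slicing}
This example is simpler. It uses logarithmic cut-off functions, which act weakly on Jacobians. The phenomenon is the one behind the duality between Jacobians and $\mathrm{BMO}$ in \cite{CLMS93}, but we need an estimate in terms of a single partial derivative, and we prove it directly.

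\begin{lem}\label{lem:log}
For every $r\in(0,1)$ there are $M\ge1$ and continuous functions $c_1,\dots,c_M:[-1,2]\to[0,1]$, each supported in an interval of length at most $r$, with the following properties. On $[0,1]$ we have $\max_ic_i=1$. If $a,b$ are Lipschitz functions of $(s,z)\in[-1,2]\times[0,r]$ whose partial derivatives are bounded by $1$, then for every $i$
\[
\bigg|\int_{-1}^2\fint_0^rc_i(s)\det\nabla(a,b)\dd z\dd s\bigg|\le r\int_{-1}^2\fint_0^r\big(|\partial_za|+|\partial_zb|\big)\dd z\dd s+\frac rM.
\]
\end{lem}
\begin{proof}
Set $e(s)\defeq\int_0^r(|\partial_za|+|\partial_zb|)(s,z)\dd z$. On a rectangle $R=[t-h,t+h]\times[0,r]$, let $\tilde a,\tilde b$ be affine in $s$ and agree with $a,b$ for $s=t\pm h$. Since $|\partial_s\tilde a|,|\partial_s\tilde b|\le1$,
\[
\int_R|\det\nabla(\tilde a,\tilde b)|\le h\big(e(t-h)+e(t+h)\big).
\]
By Stokes' theorem, the integrals of the two Jacobians over $R$ differ by the integral of $a\dd b-\tilde a\dd\tilde b$ over the sides $z=0$ and $z=r$. On each of these sides $\int\diff b=\int\diff\tilde b$, so we can subtract $a(t-h,z)$ from both $a$ and $\tilde a$. Each side then contributes at most $4h^2$. Thus
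\begin{equation}\label{eq:rect}
\bigg|\int_R\det\nabla(a,b)\bigg|\le h\big(e(t-h)+e(t+h)\big)+8h^2.
\end{equation}
Let $K\defeq\exp(1/r)$, choose an integer $M\ge4K^2/r$ and define
\[
c_i(s)\defeq r\int_{1/M}^{K/M}\one_{\{|s-i/M|\le h\}}\frac{\diff h}h.
\]
Then $0\le c_i\le1$, we have $c_i=1$ for $|s-i/M|\le1/M$, and $c_i=0$ for $|s-i/M|\ge K/M$. Integrating \eqref{eq:rect} with $t=i/M$ against $r\dd h/h$, we get
\[
\bigg|\int_{-1}^2\int_0^rc_i\det\nabla(a,b)\dd z\dd s\bigg|\le r\int_{-1}^2e(s)\dd s+\frac{4rK^2}{M^2}\le r\int_{-1}^2e(s)\dd s+\frac{r^2}M.
\]
It remains to divide by $r$.
\end{proof}

\begin{thm}[A current without slices]\label{thm:slice}
There is a compactly supported $T\in\Cur_2(c_0)$ that cannot be sliced by the first coordinate function. More precisely, if the functionals $T_s$ satisfy \eqref{eq:slice} for this function, then $T_s$ violates the continuity axiom for a.e.\ $s\in(0,1)$.
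\end{thm}
\begin{proof}
For $n\ge1$, let $c_{n,i}$, $1\le i\le M_n$, be given by Lemma \ref{lem:log} with $r=2^{-n}$. We call $s$ the first coordinate of $c_0$ and label the other ones as $z_{n,i}$. The set
\[
\XX\defeq[-1,2]\times\prod_n[0,2^{-n}]^{M_n}\subseteq c_0
\]
is compact. Let $\mu$ be the product of $\LL^1$ on the first factor and of the normalized volumes on the others, so that $\mu(\XX)=3$. Writing $\partial_{n,i}$ for the derivative in $z_{n,i}$, we define the currents
\[
T_n(f,a,b)\defeq\sum_{i=1}^{M_n}\int_\XX f\,c_{n,i}(s)\big(\partial_sa\,\partial_{n,i}b-\partial_sb\,\partial_{n,i}a\big)\dd\mu.
\]
For a $1$-Lipschitz function $a$ we have $|\partial_sa|+\sum_{n,i}|\partial_{n,i}a|\le1$ a.e., which gives \eqref{eq:seriesmass}.

To obtain \eqref{eq:seriescont}, in the $i$-th integral we freeze the variables $s$ and $z_{n,i}$ of $f$ at a point of the support of $c_{n,i}$ and at $0$ respectively. The total error is at most $6\cdot2^{-n}\Lip(f)$. We then apply Lemma \ref{lem:log} in these two variables and find
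\[
|T_n(f,a,b)|\le6\cdot2^{-n}\Lip(f)+2^{-n}\sup|f|\sum_{i=1}^{M_n}\bigg(\int_\XX\big(|\partial_{n,i}a|+|\partial_{n,i}b|\big)\dd\mu+\frac1{M_n}\bigg).
\]
The last sum is at most $7$. By Lemma \ref{lem:series}, $T\defeq\sum_nT_n$ is a current.

For every $\psi\in C_c(\RR)$ we have $T(\psi(s),s,z_{n,i})=\int\psi\,c_{n,i}\dd s$. Hence \eqref{eq:slice} implies that, for a.e.\ $s\in(0,1)$,
\[
T_s(1,z_{n,i})=c_{n,i}(s)\qquad\text{for all }n,i.
\]
Fix such an $s$, and for every $n$ choose $i_n$ with $c_{n,i_n}(s)=1$. The coordinate functions $z_{n,i_n}$ are $1$-Lipschitz and tend to zero at every point of $c_0$, whereas $T_s(1,z_{n,i_n})=1$ for every $n$.
\end{proof}

\end{document}
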